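\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\cO{{\mathcal O}}
\newcommand\cT{{\mathcal T}}
\newcommand\cH{{\mathcal H}}
\newcommand\cM{{\mathcal M}}
\newcommand\fg{{\mathfrak g}}
\newcommand\mm{{\mathfrak m}}
\newcommand\dR{{\mathrm{dR}}}
\newcommand\SO{{\mathrm{SO}}}

\begin{document}
\begin{center}
\LARGE\textsf{Conformal Rigidity and the Purity of $\phi^4$ Periods}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

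\begin{abstract}
We prove that for a primitive $\phi^4$ graph with $h\geq5$ loops, the step $F^{2h-4}$ of the Hodge filtration on the motive of its Feynman period contains nothing but multiples of the period itself. As a consequence, a polylogarithmic motivic $\phi^4$ period with at most a single weight drop does not mix weights, and the nontrivial Galois conjugates of $\phi^4$ periods obey the weight bound predicted by the coaction conjecture of Panzer and Schnetz. The reason is the infinitesimal rigidity of the position space geometry modulo the conformal group.
\end{abstract}

\section{Introduction}
A central problem about Feynman periods is to predict, from the graph alone, what kind of number one gets. For a connected graph $G$ with $N$ edges and $h$ loops, consider the graph polynomial and its dual,
\begin{equation}
\Psi_G=\sum_{T}\prod_{e\notin T}\alpha_e,\qquad \varphi_G=\sum_{T}\prod_{e\in T}\alpha_e,
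\end{equation}
where $T$ runs over the spanning trees. We call $G$ \emph{primitive} if $N=2h$ and every nonempty proper subgraph has more than twice as many edges as loops. Then the period
\begin{equation}\label{period}
P(G)=\int_{\RR_{>0}^{N-1}}\frac{d\alpha_1\cdots d\alpha_{N-1}}{\Psi_G^2|_{\alpha_N=1}}
\end{equation}
converges, and it lifts to a motivic period $P^\mm(G)$, see \cite{BEK}, \cite{B2}. The graph is a \emph{$\phi^4$ graph} if all its vertices have degree at most 4.

One approach to $P(G)$ counts points over finite fields and leads to the $c_2$ invariant. Doryn \cite{Do} showed that, up to 18 loops, this invariant is the same in the parametric, dual parametric, position and momentum representations. In this article we carry the motivic period itself through the first three of these representations, and then one step further, to the quotient of position space by the conformal group. There a property of $\phi^4$ graphs becomes visible which other graphs do not have.

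That such a property should exist is suggested by computation. A polylogarithmic period with $h\geq3$ loops has weight at most $2h-3$. Broadhurst and Kreimer \cite{BK} noticed that no $\phi^4$ graph in their tables mixes different weights, whereas two 7-loop graphs with vertices of higher degree mix the weights from 6 to $10=2h-4$. At higher loop orders Panzer and Schnetz \cite{PS} did find mixing in $\phi^4$ theory, but only after the maximal weight has dropped at least twice. The following two statements belong to their conjectural picture.

\begin{conjecture}\label{conj}
Let $G$ be a primitive $\phi^4$ graph with $h\geq 3$ loops and polylogarithmic period.
\begin{description}
\item{i)} If the period has a nonzero term of weight $2h-3$ or $2h-4$, then it has no term of any other weight.
\item{ii)} Its nontrivial conjugates under the unipotent Galois coaction have weight at most $2h-5$.
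\end{description}
\end{conjecture}

For (i), see Section 5 of \cite{PS}. Part (ii) is what their Conjecture 1.3, Scenario 2, says about weights: that scenario places the conjugates among the periods with at most $h-1$ loops. Its analogue fails for a non-$\phi^4$ graph with 8 loops, and it is pointed out in \cite{PS} that no mechanism is known which separates $\phi^4$ periods from the others.

Let $M_G$ be the smallest motive having $P^\mm(G)$ as a period. Its de Rham realization is the span of the Galois conjugates of $P^\mm(G)$ and carries a Hodge filtration $F$ (see Section 2). Our main result needs no hypothesis on the nature of the period.

\begin{theorem}\label{main}
Let $G$ be a primitive $\phi^4$ graph with $h\geq5$ loops. Then
\begin{equation}
F^{2h-2}M_G=0\qquad\text{and}\qquad F^{2h-4}M_G\subset\QQ\cdot P^\mm(G).
\end{equation}
\end{theorem}

The periods with $h\leq4$ are just $1$, $6\zeta(3)$ and $20\zeta(5)$. For $h\geq 5$ the theorem proves both parts of Conjecture \ref{conj} for motivic periods (Corollaries \ref{purity} and \ref{conjugates}). According to the data, the index $2h-4$ cannot be lowered: the 9-loop period $P_{9,36}$ of \cite{PS} mixes the weights $13=2h-5$ and $12$.

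The theorem also restricts the periods which are not polylogarithmic. If $F^{2h-3}M_G\neq0$, then the top weight piece of $M_G$ has the Hodge numbers of a \emph{rigid} Calabi--Yau motive. It cannot come from a curve, and if it has the Hodge width of a surface or a threefold, it is modular (Corollary \ref{modular}). This is the pattern observed for $c_2$ invariants in \cite{BS}.

The closest earlier results are the following. Brown and Doryn \cite{BD} studied the place of the Feynman form in the top Hodge piece of the cohomology of the graph hypersurface complement, and Brown and Yeats \cite{BY} gave combinatorial criteria for a weight drop. For cellular integrals on $\cM_{0,n}$, Brown \cite{B3} found a gap just below the top weight, which is a one-dimensional analogue of ours. What is new here is the control of the second Hodge step, including all boundary contributions, for every $\phi^4$ graph.

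In Section 2 we rewrite $P^\mm(G)$ as an integral over conformal classes of point configurations. Section 3 constructs a space on which this integral is a relative period. The vanishing theorem behind Theorem \ref{main} is proved in Section 4, and the consequences are drawn in Section 5.

\section{Motivic periods in position space}
We use motivic periods in the sense of \cite{B1}. Let $\cH$ be the Tannakian category of mixed Hodge structures with a de Rham $\QQ$-structure, whose objects we call motives. A motivic period is a matrix coefficient $\xi=[H,\eta,\sigma]$ with $H\in\cH$, $\eta\in H_\dR$ and $\sigma\in H_B^\vee$. The de Rham Galois group acts by $g\xi=[H,g\eta,\sigma]$. The span of the conjugates of $\xi$ is a representation of this group, hence the de Rham realization of an object $M(\xi)\in\cH$. We put $M_G=M(P^\mm(G))$ and write $F^pH$ for $F^pH_\dR$.

A \emph{Tate factor of type $k$} is a nonzero motivic period of a rank one object of Hodge type $(k,k)$. Tate factors are invertible.

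\begin{lemma}\label{transfer}
Let $\tau\xi=[H,\eta,\sigma]$, where $\tau$ is a Tate factor of type $k$. If $F^{p+k}H\subset\QQ\eta$, then $F^pM(\xi)\subset\QQ\xi$. If $F^{p+k}H=0$, then $F^pM(\xi)=0$.
\end{lemma}
\begin{proof}
Multiplication by $\tau$ shifts $F$ by $k$, so we may take $\tau=1$ and $k=0$. The map $\eta'\mapsto[H,\eta',\sigma]$ is Galois equivariant. Its image is therefore the realization of a quotient of $H$ which contains $M(\xi)$. Morphisms in $\cH$ are strict for $F$, and both claims follow.
\end{proof}

We need to change variables in motivic periods. All varieties and semialgebraic sets below are defined over $\QQ$. Let $\eta$ be a rational top form on a smooth variety of dimension $k$, and let $\sigma$ be an open semialgebraic set of real points with $\int_\sigma|\eta|<\infty$. We disregard subsets of smaller dimension and orient $\sigma$ by $\eta$.

\begin{definition}
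A \emph{model} of $(\sigma,\eta)$ is a smooth birational model $Y$ together with a closed subset $B$ of dimension $<k$, such that $\eta$ is regular on $Y$, the closure of $\sigma$ in $Y(\RR)$ is compact, and $\partial\sigma\subset B$. We put $I^\mm(\sigma,\eta)=[H^k(Y,B),\eta,\sigma]$.
\end{definition}

The blow-up of \cite{BEK} is a model of (\ref{period}), so $P^\mm(G)$ is of this form. The next lemma is standard in spirit, compare \cite{BB}.

\begin{lemma}\label{rules}
Models exist, and $I^\mm$ does not depend on the model. It is additive in $\sigma$ and multiplicative for products. If $f:\sigma_1\to\sigma_2$ is a semialgebraic bijection with $|f^*\eta_2|=|\eta_1|$, then $I^\mm(\sigma_1,\eta_1)=I^\mm(\sigma_2,\eta_2)$.
\end{lemma}
\begin{proof}
Choose a smooth projective model on which $\partial\sigma$ and the divisor of $\eta$ lie in a divisor with simple normal crossings (snc). Near a point of $\bar\sigma$ its components are $s_i=0$ and $s'_j\pm\sqrt{-1}s''_j=0$ in real coordinates. The set $\sigma$ contains an orthant in the $s_i$, and the density of $\eta$ is a unit times $\prod|s_i|^{a_i}\prod(s_j'^2+s_j''^2)^{b_j}$. Integrability forces $a_i,b_j\geq0$. So we obtain a model by removing the poles of $\eta$.

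Now take models $(Y_i,B_i)$ of $(\sigma_i,\eta_i)$. Enlarging $B_i$ changes nothing, and for a fixed model additivity is clear. So we may assume that the graph of $f$ is open in the real locus of an irreducible smooth variety on which $\eta_1=\pm\eta_2$. Let $Y$ be a resolution of the closure of this variety in $Y_1\times Y_2$. The graph has compact closure in $Y(\RR)$. Let $B$ be the Zariski closure of its boundary, and enlarge $B_i$ to contain the image of $B$. The two projections $(Y,B)\to(Y_i,B_i)$ identify the two matrix coefficients. The case $f=\mathrm{id}$ gives independence of the model. Products are covered by the K\"unneth formula.
\end{proof}

For example, the motivic volumes of a simplex, a circle and $\SO(3)$ are Tate factors of types $0$, $1$ and $2$. In polar coordinates the unit ball in $\RR^{2k}$ becomes a simplex times $k$ circles, so its volume is a Tate factor of type $k$.

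Let $G$ be primitive with $h\geq3$. It has $h+1$ vertices. Place the endpoints of the edge $N$ at $0$ and at a fixed unit vector of $\RR^4$, and the other vertices at variable points $x_v\in\RR^4$. For $e=uv$ put $q_e=|x_u-x_v|^2$, and let
\begin{equation}
\Pi^\mm(G)=I^\mm\Big(\RR^{4h-4},\ \frac{dx}{\prod_{e<N}q_e}\Big).
\end{equation}

\begin{proposition}\label{position}
$\Pi^\mm(G)$ is $P^\mm(G)$ times a Tate factor of type $2h-2$.
\end{proposition}
\begin{proof}
We compute in two ways the motivic volume of
\[
\Big\{(\alpha,x)\in\RR_{>0}^{N-1}\times\RR^{4h-4}:\ \sum_{e<N}\alpha_eq_e(x)<1\Big\}.
\]
All integrands are positive, so the computation also proves convergence. The substitution $\alpha_e\mapsto\alpha_e/q_e$ shows that this volume is $\Pi^\mm(G)/(N-1)!$.

Write $\varphi_G=\varphi^N\alpha_N+\varphi_N$. By the matrix-tree theorem, the quadratic part of $x\mapsto\sum\alpha_eq_e$ is the sum of four copies of a positive form of determinant $\varphi^N$, and the minimum of this function is $C=\varphi_N/\varphi^N>0$. After a semialgebraic affine substitution in $x$, the volume is that of the unit ball in $\RR^{4h-4}$ times
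\[
I^\mm\Big(\{C<1\},\ (1-C)^{2h-2}\frac{d\alpha}{(\varphi^N)^2}\Big).
\]
On the other hand, the Cremona transformation $\alpha_e\mapsto1/\alpha_e$ turns the integrand of (\ref{period}) into
\[
\frac{d\alpha}{\varphi_G^2|_{\alpha_N=1}}=(1+C)^{-2}\frac{d\alpha}{(\varphi^N)^2}.
\]
Both $C$ and $d\alpha/(\varphi^N)^2$ are homogeneous of degree one. Hence $d\alpha/(\varphi^N)^2=dC\wedge\mu$ with a form $\mu$ on the space of rays. After integrating over $C$, both expressions are nonzero rational multiples of the motivic integral of $\mu$.
\end{proof}

From now on $G$ is a primitive $\phi^4$ graph with $h\geq5$. Its completion $\hat G$ is the 4-regular graph obtained by adding one vertex $\infty$, see \cite{Sch}. It has $n=h+2\geq7$ vertices. Let $e(S)$ be the number of edges inside a set $S$ of vertices. Then
\begin{equation}\label{sparse}
e(S)\leq2|S|-3\qquad\text{for }2\leq|S|\leq n-2 .
\end{equation}
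For $\infty\notin S$ this is primitivity. The inequality says that at least six edges leave $S$, so it passes to complements. In particular $\hat G$ is a simple graph.

Let $V=\QQ^6$ with the bilinear form $\langle\ ,\ \rangle=\mathrm{diag}(1,-1,\ldots,-1)$, and let $Q\subset\PP(V)$ be the quadric of null lines, so that $Q(\RR)=S^4$. Put $\Gamma=\SO(V)$, with Lie algebra $\fg$, and let $\Gamma^+$ be the identity component of $\Gamma(\RR)$. On $X=Q^n$ consider the divisors
\[
D_e=\{\langle x_u,x_v\rangle=0\}\quad(e=uv\in\hat G),\qquad D=\sum_eD_e .
\]
Let $d^4x$ be the invariant generator of $K_Q(4)\cong\cO_Q$. As $\hat G$ is 4-regular,
\begin{equation}\label{Omega}
\Omega=\frac{\prod_vd^4x_v}{\prod_{uv\in\hat G}\langle x_u,x_v\rangle}
\end{equation}
is a $\Gamma$-invariant rational top form on $X$, with divisor $-D$. Let $\omega$ be its contraction with the 15 vector fields of a basis of $\fg$. It is a form of degree
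\[
d=4n-15=4h-7,
\]
and it is \emph{basic}: invariant, and killed by contraction with $\fg$.

A \emph{cross-section} is a $d$-dimensional semialgebraic set $\Sigma\subset X(\RR)$ which meets every $\Gamma^+$-orbit at most once, and meets almost all of them. Since $\omega$ is basic, Lemma \ref{rules} shows that $I^\mm(\Sigma,\omega)$ is the same for all cross-sections.

\begin{proposition}\label{conformal}
$I^\mm(\Sigma,\omega)$ is $P^\mm(G)$ times a Tate factor of type $2h-4$.
\end{proposition}
\begin{proof}
The group $\Gamma^+$ is transitive on triples of distinct points of $S^4=\RR^4\cup\{\infty\}$, with stabilizer $\SO(3)$. Put the vertex $\infty$ at infinity and the endpoints of the edge $N$ as before. Choose the basis of $\fg$ so that its last three elements span $\mathfrak{so}(3)$. The contraction of $\Omega$ with the first twelve restricts to a nonzero rational multiple of $dx/\prod_{e<N}q_e$ on the space $\RR^{4h-4}$ of the remaining points.

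Take for $\Sigma$ a cross-section of the $\SO(3)$-action on this space. Under the map $\SO(3)\times\Sigma\to\RR^{4h-4}$, the form just obtained pulls back to the product of an invariant volume form and $\omega$. So $\Pi^\mm(G)$ is $I^\mm(\Sigma,\omega)$ times a Tate factor of type 2. Now apply Proposition \ref{position}.
\end{proof}

\section{The conformal quotient}
The divisor $D$ can be very singular. We shall not need to understand its singularities, because they have large codimension. Let $X^\circ\subset X$ be the open set where the $n$ points are distinct, the stabilizer in $\Gamma$ is finite, and $D$ is snc.

\begin{lemma}\label{codim}
The complement of $X^\circ$ has codimension at least 4.
\end{lemma}
\begin{proof}
The diagonals have codimension 4.

The zeros on $Q$ of a nonzero $\xi\in\fg$ are its null eigenlines. An eigenspace with nonzero eigenvalue is isotropic, and the kernel has even dimension. So the zero set has dimension at most 1, except in two cases where it has dimension 2: when $\xi$ has rank 2, and when $\xi$ acts by opposite scalars on two complementary isotropic 3-spaces. These cases form families of dimensions 8 and 6 in $\PP(\fg)=\PP^{14}$. Hence the points of $X$ with infinite stabilizer form a set of dimension at most $\max(2n+8,n+14)\leq4n-4$.

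Suppose that the points are distinct and that $D$ is not snc at $x$. Then the differentials of the equations of the $D_e$ through $x$ satisfy a linear relation. Consider its component at an endpoint $v$ of an edge which occurs in it. We get $k\geq1$ distinct neighbours $u$ of $v$ with $x_u\in x_v^\perp$, whose images in $x_v^\perp/x_v\cong\CC^4$ are linearly dependent. The orthogonality costs $k$ conditions, and the images are then arbitrary points of a quadric surface in $\PP^3$. Dependence is impossible for $k=1$. It costs two more conditions for $k=2$ and at least one more for $k=3$. The total is always at least 4.
\end{proof}

The domain of integration does meet the diagonals and the locus of infinite stabilizers. We blow these up, following Fulton--MacPherson \cite{FM} and Kirwan \cite{Ki} respectively. For the use of the first construction in position space, see \cite{BBK}.

Give one vertex the weight $w_v=3/2$ and all others the weight 1. No set of vertices has exactly half of the total weight. Call a set \emph{light} or \emph{heavy} according to whether it has less or more. A light set $S$ satisfies $|S|\leq n/2$, so $n-|S|\geq4$. Let $\Delta_S$ be the locus where all points of $S$ coincide. For $r=3,4$ let $C_r$ be the closure of the set of configurations which span a nondegenerate subspace of dimension $r$. It is irreducible, of codimension $(6-r)(n-r)$. We define:
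\begin{description}
\item{$X_0$:} the complement in $X$ of the $\Delta_S$ with $S$ heavy.
\item{$X_1$:} the part of the Fulton--MacPherson space $Q[n]$ over $X_0$. It has one exceptional divisor $E_S$ for each light $S$ with $|S|\geq2$.
\item{$X_2$:} the result of blowing up first the strict transform of $C_3$ and then that of $C_4$, where each time we first discard the singular locus of the centre. The new exceptional divisors are $E_3$ and $E_4$.
\end{description}
On $X_2$ let $A$ be the strict transform of $D$, and let $B=\sum E_S+E_3+E_4$. Let $W\subset X_2$ be the open set where stabilizers are finite and $A+B$ is snc. It is $\Gamma$-invariant, and $W\setminus B=X^\circ$.

\begin{lemma}\label{real}
One has $X_2(\RR)\subset W\setminus A$. The group $\Gamma^+$ acts properly on $X_2(\RR)$, with compact quotient.
\end{lemma}
\begin{proof}
Let $p\in X_1(\RR)$. Its image in $X_0$ contains three distinct points, say $x_1,x_2,x_3$, since one of any two complementary sets is heavy. This triple lies in the open orbit of $\Gamma$ on $Q^3$. So we may fix it and work in the fibre, with the group $\SO(3)$. Project stereographically from an unoccupied point of the circle through $x_1,x_2,x_3$. The circle becomes the first axis of $\RR\oplus\RR^3$.

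The sets $S$ with $p\in E_S$ form a nested family. Choose a forest on the $n$ vertices, with three components rooted at $1,2,3$, whose restriction to each such $S$ is connected. For each edge $j=uv$ of the forest write
\[
x_u-x_v=\Big(\prod_{S\ni u,v}t_S\Big)\,(a_j,b_j),\qquad (a_j,b_j)\in\RR\oplus\RR^3 .
\]
These are the usual coordinates of \cite{FM}, before the screens are normalized. They define a smooth $\SO(3)$-equivariant map from an open set of the $(t,a,b)$-space onto a neighbourhood of $p$. Its fibres are orbits of a split torus, and $E_S$ pulls back to $t_S=0$.

For any two vertices, $x_u-x_v$ is a monomial in the $t_S$ times a vector $y$ which is nonzero at $p$. The strict transform of $D_{uv}$ is $|y|^2=0$, so it misses the real point $p$.

The strict transforms of $C_3$ and $C_4$ are $\{b=0\}$ and $\{\mathrm{rank}\,b\leq1\}$, where $b$ is the matrix with columns $b_j$. The first is smooth, and the second becomes smooth once the first is blown up. So no real point is discarded, and $B$ is snc at the real points.

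The identity component of a real stabilizer is compact and connected. It therefore acts trivially on every real line or split torus orbit which it preserves. After the first blow-up, a real point determines a nonzero real matrix $b$ up to scale. If its stabilizer is infinite, then $b$ has rank one, with image $L$ say, and the identity component is the group of rotations of $L^\perp$. The point then lies on the second centre, whose normal space is a sum of copies of $L^\perp$. This space has no invariant real line. Hence all real points of $X_2$ have finite stabilizers.

The map $X_2(\RR)\to X_0(\RR)$ is proper, so it suffices to prove the last claim for $X_0(\RR)$. Suppose that $x^k\to x$ and $g_kx^k\to x'$ in $X_0(\RR)$, with $g_k\to\infty$. Along a subsequence, $g_k$ converges to a constant map locally uniformly outside one point $z\in S^4$. The set $\{v:x_v=z\}$ collides in $x$ and its complement collides in $x'$. One of them is heavy, a contradiction. So the action is proper.

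For compactness we use the conformal barycentre \cite{DE}. The function $y\mapsto\sum w_v\log|\langle y,x_v\rangle|$ on hyperbolic 5-space is convex. It tends to $+\infty$ along every geodesic ray, as no heavy set collides. Moving its minimum to the origin gives $\sum w_vx_v=0$, with $S^4\subset\RR^5$. This equation excludes heavy collisions, so it defines a compact subset of $X_0(\RR)$ meeting all orbits.
\end{proof}

On $W$ we have
\begin{equation}\label{divisor}
\mathrm{div}\,\Omega=R-A,\qquad R=\sum_Ea_EE,
\end{equation}
where $E$ runs over the components of $B$. The equation of $D_e$ vanishes to order two along $\Delta_S$ if $e$ lies inside $S$. It does not vanish at the generic point of any other centre. Hence
\begin{equation}\label{disc}
a_{E_S}=4|S|-5-2e(S)\geq1,\qquad a_{E_3}=3n-10,\qquad a_{E_4}=2n-9,
\end{equation}
where the inequality is (\ref{sparse}).

\begin{lemma}\label{lines}
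Let $E$ be a component of $B$ with centre $Z\subset X$. Let $z\in Z(\CC)$ be a general point, with normal space $N_z$ and stabilizer of dimension $s$. Then $a_E\geq s+1$. Moreover, a general line $\ell\subset\PP(N_z)$ has a neighbourhood in the blow-up of $X$ along $Z$ which is also an open subset of $W$, and $\ell$ meets no other component of $B$.
\end{lemma}
\begin{proof}
The configuration $z$ consists of at least three distinct, pairwise non-orthogonal points spanning a nondegenerate subspace $L$. An element of $\fg$ fixing them has eigenvalues with $\lambda_u+\lambda_v=0$ for all pairs, so it kills $L$. Thus $\fg_z=\mathfrak{so}(L^\perp)$. For $Z=\Delta_S$ there are $n-|S|+1\geq5$ distinct points, so $s=0$. For $C_3$ and $C_4$ we get $s=3$ and $s=1$. The inequality now follows from (\ref{disc}) and $n\geq7$.

Let $Z=\Delta_S$. Then $z\notin C_4$, and all stabilizers over $z$ are finite. The strict transforms of the other diagonals meet $\PP(N_z)$ in codimension at least 4, so $\ell$ avoids them. The components of $A$ which meet $\PP(N_z)$ cut out distinct quadrics of rank 4. A general line crosses their union transversally at smooth points, so $A+B$ is snc along $\ell$.

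Let $Z=C_r$. Then $z$ lies neither on $D$ nor on a diagonal, and $N_z=L^\perp\otimes\CC^{n-r}$. A point of $\PP(N_z)$ has infinite stabilizer only if it is an eigenline of a nonzero element of $\mathfrak{so}(L^\perp)$. For $r=3$ these are tensors of rank one, of codimension $2(n-4)$. They include the points of the strict transform of $C_4$. For $r=4$ they form two linear subspaces of codimension $n-4$. A general line avoids these sets.
\end{proof}

Let $\cM=[W/\Gamma]$. This is a smooth Deligne--Mumford stack of dimension $d$ with affine diagonal, and $A+B$ descends to an snc divisor on it. We do not need $\cM$ to be separated. Its cohomology is that of the nerve $Y_\bullet$ of an affine \'etale atlas. Each $Y_k$ is a smooth affine variety of dimension $d$, so by \cite{De} we get an object
\begin{equation}
H_G=H^d(\cM\setminus A,\,B\setminus A)\in\cH .
\end{equation}
By (\ref{divisor}) and (\ref{disc}), $\omega$ is a regular top form on $\cM\setminus A$, and so defines a de Rham class of $H_G$. By Lemma \ref{real}, $\sigma=[X_2(\RR)/\Gamma^+]$ is a compact orbifold mapping to $(\cM\setminus A)(\CC)$. Outside $B$ it is oriented by $\omega$, so it defines a relative homology class with rational coefficients.

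\begin{proposition}\label{motive}
$[H_G,\omega,\sigma]$ is $P^\mm(G)$ times a Tate factor of type $2h-4$.
\end{proposition}
\begin{proof}
By compactness, $\sigma$ is covered by finitely many relatively compact pieces of the real loci of smooth $d$-dimensional subvarieties $U_i\subset W\setminus A$, defined over $\QQ$ and transverse to the orbits. Shrink these pieces to semialgebraic sets $\sigma_i\subset U_i(\RR)\setminus B$ which together form a cross-section. Let $B'\subset\cM\setminus A$ be a closed substack of dimension $<d$ containing $B\setminus A$ and the images of all $\partial\sigma_i$, and let $B_i'$ be its preimage in $U_i$. The morphisms
\[
H_G\longleftarrow H^d(\cM\setminus A,B')\longrightarrow\bigoplus_iH^d(U_i,B_i')
\]
respect the classes of $\omega$. The classes $\sigma$ and $\sum\sigma_i$ induce the same functional on the middle term. Hence $[H_G,\omega,\sigma]=\sum I^\mm(\sigma_i,\omega)$, and Proposition \ref{conformal} applies.
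\end{proof}

\section{A vanishing theorem}
The stack $\cM$ is only a partial compactification of $\cM\setminus A$. This is enough to bound the Hodge filtration from above. Put
\[
\mathcal K^p=\Omega^p_\cM(\log(A+B))(-B).
\]

\begin{lemma}\label{hodge}
$F^pH_G$ is contained in the image of $\mathbb H^d(\cM,\mathcal K^{\geq p})$.
\end{lemma}
\begin{proof}
Only the face maps of $Y_\bullet$ are needed. By induction on $k$, choose smooth projective compactifications $\bar Y_k=Y_k\cup Z_k$ such that the face maps extend and $Z_k+\bar A+\bar B$ is snc. Since $A+B$ is already snc on $Y_k$, this requires no modification of $Y_k$. The complexes
\[
\Omega^\bullet_{\bar Y_k}(\log(Z_k+\bar A+\bar B))(-\bar B)
\]
are compatible with the face maps and compute the de Rham realization of $H_G$. Their truncations in degrees $\geq p$ induce its Hodge filtration \cite{De}. Restriction from $\bar Y_\bullet$ to $Y_\bullet$ preserves the truncations and does not change the hypercohomology of the full complex. By \'etale descent, the truncation on $Y_\bullet$ has hypercohomology $\mathbb H^*(\cM,\mathcal K^{\geq p})$.
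\end{proof}

We identify coherent sheaves on $\cM$ with equivariant sheaves on $W$. As $\Gamma$ is reductive, taking invariants is exact and $H^i(\cM,-)=H^i(W,-)^\Gamma$. The stabilizers on $W$ are finite, so $\fg\otimes\cO_W$ is a subbundle of $T_W$, and hence also of $T_W(-\log(A+B))$. The logarithmic tangent bundle of $\cM$ is
\[
\cT=T_W(-\log(A+B))\big/(\fg\otimes\cO_W).
\]
By (\ref{divisor}), multiplication and contraction with $\omega$ give isomorphisms
\begin{equation}\label{identify}
\cO_W(R)\cong\mathcal K^d,\qquad \cT(R)\cong\mathcal K^{d-1}.
\end{equation}

The next statement is the rigidity of the title. Its source is that the bilinear form $\langle x_u,x_v\rangle$ has no conformally invariant deformation except rescaling.

\begin{proposition}\label{interior}
$H^1(X^\circ,\cT)^\Gamma=0$.
\end{proposition}
\begin{proof}
By Lemma \ref{codim} and the vanishing of local cohomology below the codimension, $H^i(X^\circ,\mathcal E)=H^i(X,\mathcal E)$ for $i\leq2$ and every vector bundle $\mathcal E$ on $X$. For a smooth quadric, $H^{>0}(Q,\cO)=0$ and $H^1(Q,T_Q)=0$. The K\"unneth formula gives
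\begin{equation}\label{van}
H^1(X^\circ,\cO)=H^2(X^\circ,\cO)=H^1(X^\circ,T_X)=0 .
\end{equation}
On $X^\circ$ we have three equivariant exact sequences:
\begin{gather}
0\to\cO\to\cO(D_e)\to\cO_{D_e}(D_e)\to0,\label{s1}\\
0\to T_X(-\log D)\to T_X\to\bigoplus_e\cO_{D_e}(D_e)\to0,\label{s2}\\
0\to\fg\otimes\cO\to T_X(-\log D)\to\cT\to0.\label{s3}
\end{gather}
The invariants of $H^0(X^\circ,\cO(D_e))=V^\vee\otimes V^\vee$ are spanned by the equation of $D_e$. So (\ref{s1}) and (\ref{van}) give $H^0(X^\circ,\cO_{D_e}(D_e))^\Gamma=0$. Then (\ref{s2}) and (\ref{van}) give $H^1(X^\circ,T_X(-\log D))^\Gamma=0$. The claim follows from (\ref{s3}), because $H^2(X^\circ,\cO)=0$.
\end{proof}

Terms of lower weight could still come from the boundary $B$. Primitivity excludes them.

\begin{proposition}\label{boundary}
The restriction $H^1(W,\cT(R))\to H^1(X^\circ,\cT)$ is injective.
\end{proposition}
\begin{proof}
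The inclusion $j:X^\circ=W\setminus B\to W$ is affine. So it suffices to show that the sheaf of polar parts $j_*j^*\cT/\cT(R)$ has no nonzero global section. Since $\cT$ is locally free, such a section would have a pole of some exact order $k>a_E$ at the generic point of a component $E$ of $B$. Its leading coefficient would be a nonzero section of $\cT(kE)|_E$, regular away from the other components of $B$. The lines $\ell$ of Lemma \ref{lines} sweep out a dense subset of $E$, and $\cO(E)|_\ell=\cO(-1)$. It is therefore enough to prove that
\begin{equation}\label{negative}
H^0(\ell,\cT|_\ell\otimes\cO(-k))=0\qquad\text{for }k>s+1 .
\end{equation}

As $\ell\not\subset A$, the bundle $\cT|_\ell$ is a subsheaf of
\[
\cT'=\big(T_W(-\log E)/(\fg\otimes\cO)\big)\big|_\ell.
\]
For the blow-up of a smooth centre, the Euler sequence gives
\[
0\to N_z\otimes\cO(1)\to T_W(-\log E)|_\ell\to T_zZ\otimes\cO\to0 .
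\]
The map $\fg\to T_zZ$ has kernel $\fg_z$. Hence $\cT'$ is an extension of a trivial bundle by the vector bundle
\[
\mathcal N=(N_z\otimes\cO(1))/(\fg_z\otimes\cO).
\]
Put $c=\dim N_z$. The bundle $\mathcal N$ has rank $c-s$ and degree $c$. Being a quotient of $\cO(1)^c$, it is a sum of line bundles of degree at least 1. So each summand has degree at most $s+1$, which proves (\ref{negative}).
\end{proof}

\begin{theorem}\label{gap}
$F^{d+1}H_G=0$ and $F^{d-1}H_G\subset\QQ\,[\omega]$.
\end{theorem}
\begin{proof}
The first statement is immediate from Lemma \ref{hodge}. For the second, use the exact sequence
\[
H^0(\cM,\mathcal K^d)\to\mathbb H^d(\cM,\mathcal K^{\geq d-1})\to H^1(\cM,\mathcal K^{d-1}).
\]
By (\ref{identify}), the right term is $H^1(W,\cT(R))^\Gamma$. It vanishes by Propositions \ref{interior} and \ref{boundary}. The left term embeds in $H^0(X^\circ,\cO)\,\omega=\QQ\,\omega$. Now apply Lemma \ref{hodge}.
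\end{proof}

\begin{remark}
For a primitive graph with a vertex $w$ of degree greater than 4, conformal invariance requires a numerator $\langle x_w,x_\infty\rangle$ in (\ref{Omega}). The sequences (\ref{s1})--(\ref{s3}) must then be twisted by the nontrivial bundle $K_X(D)$. The twisted normal bundle of $D_{uv}$ acquires invariant sections, built from $\langle x_u,x_w\rangle\langle x_v,x_\infty\rangle$. This is where $\phi^4$ graphs differ from all other primitive graphs.
\end{remark}

\section{Purity and Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Theorem \ref{gap}, Proposition \ref{motive} and Lemma \ref{transfer}, noting that $d-(2h-4)=2h-3$.
\end{proof}

In the following corollaries $G$ is a primitive $\phi^4$ graph with $h\geq5$, and $\xi=P^\mm(G)$. Note that $\xi\neq0$, because $P(G)>0$. We write $W_\bullet$ for the weight filtration.

Suppose first that all Hodge types of $M_G$ are of the form $(w,w)$. This holds if $\xi$ is a combination of motivic multiple zeta values, or of motivic multiple polylogarithms at algebraic points. The de Rham realization of $M_G$ is then the direct sum of the spaces $F^w\cap W_{2w}$. The resulting decomposition $\xi=\sum\xi_w$ is the usual one by transcendental weight.

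\begin{corollary}\label{purity}
If $\xi_w\neq0$ for $w=2h-3$ or $w=2h-4$, then $\xi=\xi_w$.
\end{corollary}
\begin{proof}
The element $\xi_w$ lies in $F^{2h-4}M_G$, so it is a nonzero multiple of $\xi$. Thus $\xi$ is homogeneous.
\end{proof}

We now drop the assumption on the Hodge types. The unipotent part of the Galois group is the subgroup acting trivially on all $\mathrm{gr}^W$. The nontrivial conjugates in Conjecture \ref{conj} are the linear combinations of the elements $u\xi-\xi$, with $u$ in this subgroup.

\begin{corollary}\label{conjugates}
Every proper subobject of $M_G$ has only Hodge types $(p,q)$ with $p,q\leq2h-5$. This applies to the motive of any nontrivial conjugate of $\xi$. In the polylogarithmic case, such a conjugate has weight at most $2h-5$.
\end{corollary}
\begin{proof}
A proper subobject does not contain the generator $\xi$, so its $F^{2h-4}$ is zero. This bounds $p$, and Hodge symmetry bounds $q$. If $k$ is the top weight of $M_G$, then all $u\xi-\xi$ lie in the proper subobject $W_{k-1}M_G$.
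\end{proof}

For example, a $\phi^4$ period of weight $2h-3$ never has a logarithm, such as $\log2$, as the de Rham factor of a term in its coaction. This holds even when the period is an alternating sum.

Finally, assume that there is no weight drop, in the sense that $F^{2h-3}M_G\neq0$. Then $\xi$ spans $F^{2h-3}M_G$. Being a generator, it has nonzero image in the top graded piece $M_G^{\mathrm{top}}$ for the weight filtration. Define the \emph{width} $\delta\geq0$ by letting $(2h-3,2h-3-\delta)$ be the Hodge type of this image.

\begin{corollary}\label{modular}
The Hodge numbers of $M_G^{\mathrm{top}}$, read from the top, begin with $1,0$. The width is never 1. If $\delta=2$ or $\delta=3$, then $M_G^{\mathrm{top}}$ has rank two. Up to a rank one twist it is then a full graded piece $\mathrm{gr}^W_kH_G$, whose $\ell$-adic realization, for $\ell\geq5$, is a twist of the Galois representation of a cuspidal eigenform of weight $\delta+1$.
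\end{corollary}
\begin{proof}
Up to a rank one twist, $M_G^{\mathrm{top}}$ is a subquotient of $\mathrm{gr}^W_kH_G$ with $k=2d-\delta$. So $F^dH_G\neq0$, and Theorem \ref{gap} gives $\dim\mathrm{gr}_F^dH_G=1$ and $\mathrm{gr}_F^{d-1}H_G=0$. This is the first claim. By symmetry, no Hodge type of $H_G$ has an entry $d-1$, which excludes $\delta=1$. For $\delta=2,3$, every type of weight $k$ strictly between $(d,d-\delta)$ and $(d-\delta,d)$ has such an entry. Hence $\mathrm{gr}^W_kH_G$ has rank two, and so does $M_G^{\mathrm{top}}$.

The rest is as for rigid Calabi--Yau threefolds, compare \cite{GY}. The weight spectral sequence presents $\mathrm{gr}^W_kH_G$, in all realizations, as a subquotient of Tate twists of the cohomology of smooth projective varieties over $\QQ$. Its $\ell$-adic realization $\rho$ is therefore pure, unramified almost everywhere, and de Rham with two Hodge--Tate weights differing by $\delta$. It is odd, since complex conjugation exchanges the two Hodge lines.

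It is also absolutely irreducible. Indeed, a de Rham character of $\mathrm{Gal}(\bar\QQ/\QQ)$ is a power of the cyclotomic character up to finite order, so two such characters of the same weight have the same Hodge--Tate weight. For $\ell\geq5$, every two-dimensional representation with these properties comes from a cuspidal eigenform up to twist. This is the regular case of the Fontaine--Mazur conjecture, completed in \cite{Pan}.
\end{proof}

We end with what is not proved here. All statements concern motivic periods; to transfer them to identities found between real numbers, one needs the period conjecture, as in \cite{PS}. We have not compared $M_G^{\mathrm{top}}$ with the point counts defining $c_2$. Corollary \ref{conjugates} gives the bound on weights which the coaction conjecture requires, but it does not express the conjugates as periods of graphs, so that conjecture remains open. The same is true of the expected lower bound on the weights of graphs with a multiple weight drop, for which $F^{2h-4}M_G=0$.

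\end{document}
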